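# The realization problem for alternating surgeries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the double branched cover of a non-split alternating link is positive integer surgery on a knot in $S^3$ if and only if its Goeritz lattice is a changemaker lattice. Together with McCoy's theorem on non-integer slopes, this determines which of these manifolds arise by surgery on a knot. The surgery dual can be constructed from at most two crossings of any reduced alternating diagram. As applications, we give a polynomial-time recognition algorithm and answer a question of Baker, Kegel and McCoy.

## 1. Introduction

For a connected graph $G$, let $\Lambda(G)$ be the group of integer functions on the vertices modulo constants, with norm
$$|x|^2=\sum_{\text{edges }uv}(x(u)-x(v))^2 .$$
Its determinant is the number of spanning trees of $G$.

A connected plane graph $G$ determines an alternating diagram $D_G$, whose white regions are the vertices and whose crossings are the edges. The Goeritz lattice of $D_G$ is $\Lambda(G)$. Let $X_G$ be the double cover of $B^4$ branched along the pushed-in black surface. Of the two mirror images, we choose $D_G$ so that $X_G$ has intersection form $-\Lambda(G)$ [GL]. Put $Y_G=\partial X_G$. The double branched cover of every non-split alternating link, with either orientation, is of this form. Reversing the orientation replaces $G$ by its planar dual.

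A *changemaker* is a nonzero vector $\sigma=(\sigma_0,\dots,\sigma_n)$ of nonnegative integers such that every integer between $0$ and $\sum\sigma_i$ is the sum of a subset of the entries. Greene proved the following obstruction ([G2]; see also [M3, Chapter 2]).

> Suppose $Y_G\cong S^3_p(J)$ for an integer $p>0$. Glue $X_G$ to the orientation-reversed trace of the surgery. The result has intersection form $-\mathbb Z^{n+1}$, the second homology of the trace is generated by a changemaker $\sigma$ of norm $p$, and $\Lambda(G)\cong\sigma^\perp$.

We call $\sigma$ the *changemaker of the surgery*. It determines the Alexander polynomial of $J$.

### Previous results

Greene proved the converse for lens spaces, thereby solving the lens space realization problem [G1]. He also treated connected sums of lens spaces [G2]. His method, later applied to prism manifolds [B+], enumerates the relevant changemakers and matches them with a list of known knots.

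For arbitrary alternating links, McCoy proved that the analogous obstruction is complete for half-integer slopes [M1], and then for all non-integer slopes [M2]. He left the integer case open [M2, §1.3].

The integer case is now known to behave differently. McCoy's knots all come from unknotting crossings and are strongly invertible. Baker and Luecke found asymmetric knots with integer alternating surgeries [BL]. Baker, Kegel and McCoy found knots with exactly one or exactly two alternating surgeries, and gave an algorithm that computes the alternating slopes of a given knot [BKM]. To my knowledge, the question of which manifolds $Y_G$ are integer surgeries has remained open.

### New results

For an edge $\varepsilon$, let $\kappa_\varepsilon\subset Y_G$ be the knot covering the short arc that joins the two strands at the crossing $\varepsilon$.

**Theorem 1.1.** *Let $D_G$ be a connected reduced alternating diagram with determinant $p\ge2$. The following are equivalent.*

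1. *$Y_G\cong S^3_p(J)$ as oriented manifolds, for some knot $J\subset S^3$.*
2. *$\Lambda(G)\cong\sigma^\perp$ for some changemaker $\sigma$.*
3. *Statement 1 holds for a knot whose surgery dual is either some $\kappa_\varepsilon$, or a band sum of two knots $\kappa_\alpha,\kappa_\beta$. In the second case, the core of the band covers an arc passing entirely above or entirely below the diagram.*

*Moreover, every $\sigma$ as in statement 2 is the changemaker of such a surgery. The knot $J$ can be chosen to arise from the unknot by successive right-handed full twists along unknots, with linking numbers the entries $\sigma_i\ge2$ in nondecreasing order.*

Combining this with [M2, Theorem 1.3] settles the realization problem for all slopes. Negative slopes are handled by the dual graph, and slopes with $0<|r|\le1$ yield only lens spaces or $S^3$ (see [M2, Proposition 1.4]).

**Corollary 1.2.** *Let $D_G$ be reduced and let $r>1$ be rational. Then $Y_G$ is $r$-surgery on a knot in $S^3$ if and only if $\Lambda(G)$ is an $r$-changemaker lattice in the sense of [M2].*

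**Corollary 1.3.** *Given a connected alternating diagram, one can decide in time polynomial in the number of crossings whether its double branched cover is integer surgery on a knot in $S^3$.*

Baker, Kegel and McCoy associate an integer $N$ to each nontrivial knot with a positive alternating surgery, and show that all its alternating slopes lie in $[N-1,N+1]$. They ask whether the set of alternating slopes can be exactly $\{N\}$ [BKM, Question 1.11]. This is the one case in their conjectural classification for which they had no example.

**Corollary 1.4.** *There is a knot with $N=250$ whose only alternating surgery slope is $250$.*

These results concern which manifolds and which changemakers occur. They do not classify all knots with a given surgery, a problem that contains the Berge conjecture.

### Outline

The proof uses no classification of changemakers and no list of knots.

In §2 we show that, as linear forms on $\Lambda(G)=\sigma^\perp$, the coordinate of smallest weight is a sum of two edges and the coordinate of largest weight is a single edge. In §3 we control the position of the first two edges in the plane. In §4 we use them to build a Floer simple knot in $Y_G$. In §5 we show that this knot has a surgery to an L-space homology sphere. We then identify that homology sphere as $S^3$ by induction, contracting and subdividing the edge of largest weight.

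The test vectors in Lemma 2.1 follow Greene and McCoy. The use of Floer simple surgery duals follows Hedden [H] and Rasmussen [R].

## 2. Changemaker graphs

Planarity is not used in this section. Graphs may have loops and multiple edges.

We regard an oriented edge $\varepsilon$ from $v$ to $u$ as the linear form $\varepsilon(x)=x(u)-x(v)$ on $\Lambda=\Lambda(G)$. This form is zero for a loop and primitive otherwise, and $\Lambda(G/\varepsilon)=\ker\varepsilon$. The phrase "distinct edges" always refers to the underlying unoriented edges, which may be parallel. A *bond* is a minimal nonempty edge cut.

Call $x\in\Lambda$ *short* if $|\varepsilon(x)|\le1$ for all edges $\varepsilon$. We have
$$(x-z)\cdot z=\sum_\varepsilon \varepsilon(z)\big(\varepsilon(x)-\varepsilon(z)\big).\tag{2.1}$$
Hence $x$ is short if and only if $(x-z)\cdot z\le0$ for all $z\in\Lambda$. For the "if" direction, take $z$ to be the indicator function of a superlevel set of $x$. Integer duality for minimum-cost flows gives the following.

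> **Duality.** A form $\ell\in\Lambda^*$ is a sum of at most $k$ oriented edges, with repetitions allowed, if and only if $\ell(x)\le k$ for every short $x$.

A *changemaker graph* $(G,\sigma)$ is a connected graph with an identification $\Lambda(G)=\sigma^\perp\subset\mathbb Z^{n+1}$, where $\sigma$ is a changemaker. Let $e_0,\dots,e_n$ be the standard basis, and write $\ell_i(x)=x_i$. Then
$$\sum_\varepsilon\varepsilon^2=\sum_{i=0}^n\ell_i^2\quad\text{on }\Lambda.\tag{2.2}$$

Zero entries of $\sigma$ correspond to bridges, since both correspond to pairs $\pm e_i$ of norm-one vectors of $\Lambda$. The bridge equals $\pm\ell_i$, and all other edges and coordinates vanish on $e_i$. So contracting the bridges and deleting the zero entries does not affect linear relations among the remaining edges and coordinates.

Call $(G,\sigma)$ *normalized* if $1=\sigma_0\le\dots\le\sigma_n$. In this case:

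- $\sigma_k\le1+\sum_{i<k}\sigma_i$ for all $k$, and every initial segment of $\sigma$ is a changemaker;
- $\ell_1,\dots,\ell_n$ is a basis of $\Lambda^*$;
- $G$ has $n+1$ vertices, no bridges, and $p=|\sigma|^2$ spanning trees.

A graph with $n+1$ vertices and at most $n+1$ non-loop edges has at most $n+1$ spanning trees. Therefore
$$\sigma_n\ge2\ \Longrightarrow\ G\text{ has at least }n+2\text{ non-loop edges}.\tag{2.3}$$

For $i<k$, choose $A\subset\{0,\dots,k-1\}$ with $\sum_{j\in A}\sigma_j=\sigma_k-\sigma_i$, and put
$$z^{i,k}=e_i-e_k+\sum_{j\in A}e_j\in\Lambda,\qquad u_k=z^{0,k}.$$
For any such choices, $u_1,\dots,u_n$ is a basis of $\Lambda$, and $\ell_0(u_k)\in\{1,2\}$.

**Lemma 2.1.** *Let $(G,\sigma)$ be normalized.*

*(a) Every $u_k$ is short.*

*(b) Suppose $x\in\Lambda$ has $x_0,\dots,x_i>0$. Let $k$ be the least index with $x_k\le0$, and let $z=z^{i,k}$. Then $z_i\in\{1,2\}$ and*
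$$(x-z)\cdot z\ge z_i(x_i-z_i)-x_k-1.$$
*In particular, if $x$ is short then $x_i\le2$.*

*(c) If $\sigma_1=2$, then $u_1=2e_0-e_1$ is the indicator function of one side of a bond with five edges.*

*Proof.* (a) Write $w=u_k$, and suppose $(w-y)\cdot y=\sum y_j(w_j-y_j)>0$ for some $y\in\Lambda$. Only the term $j=0$ can be positive, and it is at most $1$. So $w_0=2$, $y_0=1$, and $y_j\in\{0,w_j\}$ for $j>0$. Then one of $y$ and $w-y$ is a nonzero vector with no negative coordinate. Such a vector is not orthogonal to $\sigma$.

(b) In $\sum z_j(x_j-z_j)$, the terms with $j\ne i,k$ are nonnegative. This gives the inequality, whose right side is positive when $x_i\ge3$.

(c) Suppose $u_1=y+z$ with $y,z\in\Lambda$ nonzero and $y\cdot z\ge0$. One summand, say $y$, has norm at most $2$. Thus $y=e_i-e_j$ with $\sigma_i=\sigma_j$, which forces $i,j\ne0$. Then $y\cdot z=y\cdot u_1-2<0$, a contradiction. So $u_1$ is irreducible, and it is the indicator function of one side of a bond by [M2, Lemma 3.2]. Its norm is $5$. ∎

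**Proposition 2.2.** *In a changemaker graph, if $\sigma_i=1$ then $\ell_i$ is a sum of at most two oriented edges. If $(G,\sigma)$ is normalized and $\sigma_n\ge2$, then $\ell_0$ is neither zero nor a single edge, and $\ell_0=\alpha+\beta$ for two distinct non-loop edges.*

*Proof.* We may normalize and take $i=0$. The first statement then follows from Lemma 2.1(b) and duality.

Let $\sigma_n\ge2$. Then $\ell_0(u_1)\ne0$. If $\ell_0$ were an edge $\alpha$, then (2.2) would show that $G-\alpha$ has exactly one spanning tree, contradicting (2.3).

It remains to exclude $\ell_0=2\alpha$ with no other edge parallel to $\alpha$. In that case let $x$ be $1$ at the head of $\alpha$, $-1$ at its tail, and $0$ elsewhere. By (2.1), $(x-z)\cdot z\le1$ for all $z$. But $x_0=4$, so Lemma 2.1(b) gives a $z$ with $(x-z)\cdot z\ge2$. ∎

The next lemma drives both of our combinatorial inductions.

**Lemma 2.3 (Splitting).** *Let $(G,\sigma)$ be normalized, and let $\ell_0=\alpha+\beta$ for distinct non-loop edges. For $1\le i\le n$, put $\sigma^\beta_i=\beta(\sigma_ie_0-e_i)$.*

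*(a) $\alpha(u_k),\beta(u_k)\in\{0,1\}$ for all $k$.*

*(b) $(G/\beta-\alpha,\ \sigma^\beta)$ is a changemaker graph, with coordinates $\ell_1,\dots,\ell_n$.*

*(c) If $\sigma_n\ge2$, then $\sigma^\beta_n$ is a largest entry of $\sigma^\beta$.*

*The same statements hold with $\alpha$ and $\beta$ exchanged.*

*Proof.* (a) The vector $u_k$ is short, and $\alpha(u_k)+\beta(u_k)\in\{1,2\}$.

(b) We have $\beta=-\sum_{i\ge1}\sigma_i^\beta\ell_i$. Evaluating on $u_k$ gives
$$\sigma_k^\beta=\beta(u_k)+\sum_{j\in A\setminus\{0\}}\sigma_j^\beta.\tag{2.4}$$
Hence $0\le\sigma_k^\beta\le1+\sum_{1\le j<k}\sigma^\beta_j$ for all $k$. These inequalities imply the subset-sum property by induction. Also $\sigma^\beta\neq0$, because $\beta\ne0$.

The coordinates $\ell_1,\dots,\ell_n$ identify $\ker\beta$ with $(\sigma^\beta)^\perp$. On $\ker\beta$ we have $\ell_0=\alpha$, so (2.2) becomes
$$\sum_{\varepsilon\ne\alpha,\beta}\varepsilon^2=\sum_{i\ge1}\ell_i^2 .$$
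This form is positive definite, so $G/\beta-\alpha$ is connected, and it has the asserted lattice.

(c) Let $i,k\ge1$, and suppose $\sigma_i<\sigma_k$ are consecutive distinct values among the entries of $\sigma$. The entries smaller than $\sigma_k$, with the $i$th omitted, form a changemaker whose sum is at least $\sigma_k-\sigma_i-1$. So the set $A$ defining $u_k$ can be chosen to contain $i$, and (2.4) gives $\sigma_k^\beta\ge\sigma_i^\beta$. It follows that $\sigma_n^\beta\ge\sigma_i^\beta$ whenever $\sigma_n>\sigma_i$.

Now suppose $\sigma_i=\sigma_n$ but $\sigma_i^\beta\ne\sigma_n^\beta$. The norm-two vector $w=e_i-e_n$ has $\alpha(w)=-\beta(w)\ne0$, so all other edges vanish on it. Thus $\{\alpha,\beta\}$ is an edge cut, and $\ell_i-\ell_n=\pm(\alpha-\beta)$. If $\sigma_1=1$, the left side vanishes on $u_1=e_0-e_1$ and the right side does not. If $\sigma_1=2$, the five-edge bond of Lemma 2.1(c) properly contains the cut $\{\alpha,\beta\}$. Both are contradictions. ∎

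**Proposition 2.4.** *In a changemaker graph, if $\sigma_k$ is a largest entry, then $\ell_k$ is zero or an oriented edge.*

*Proof.* We induct on the number of coordinates. Normalize, and take $k=n\ge1$.

Suppose $\sigma_n=1$. If $x\in\Lambda$ has $x_n\ge2$, then some $x_j<0$, and $z=e_n-e_j$ gives $(x-z)\cdot z>0$. So $x$ is not short, and duality gives the result.

Now let $\sigma_n\ge2$, and suppose that $\ell_n$ is not an edge. Write $\ell_0=\alpha+\beta$ as in Proposition 2.2. The form $\ell_n$ is primitive and is not $\pm\alpha$ or $\pm\beta$, so it is nonzero on both $\ker\alpha$ and $\ker\beta$. Apply the induction hypothesis to the two graphs given by Lemma 2.3. We obtain oriented edges $\eta,\eta'$, each distinct from $\alpha$ and $\beta$, and nonzero integers $m,m'$ with
$$\ell_n=\eta+m\beta=\eta'+m'\alpha .$$

Since $\beta\ne\pm\ell_n$, some $j<n$ has $\beta(u_j)=1$. Then $\eta(u_j)=-m$, so $|m|=1$ by shortness. Likewise $|m'|=1$. Evaluating on the short vector $u_n$ shows that $m=1$ forces $\beta(u_n)=0$, and that $m'=1$ forces $\alpha(u_n)=0$. These cannot both hold. Up to symmetry, two cases remain.

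*Case 1: $m=m'=-1$.* By duality there is a short $x$ with $x_n\le-2$. It satisfies $\alpha(x)=\beta(x)=1$ and $\eta(x)=\eta'(x)=-1$, so $x_0=2$. Let $j$ be the least index with $x_j\le0$. Lemma 2.1(b) gives
$$(x-u_j)\cdot u_j\ge-x_j-1\ge-1.$$
If $j=n$, the middle term is positive, contradicting shortness. If $j<n$, then $\eta(u_j)=\beta(u_j)$ and $\eta'(u_j)=\alpha(u_j)$, and one of these equals $1$. The corresponding edge $\eta$ or $\eta'$ contributes $-2$ to (2.1), and no edge contributes positively. This is again a contradiction.

*Case 2: $m=-1$ and $m'=1$.* Here $\eta-\eta'=\alpha+\beta$. This form takes the value $1$ on $u_n$, so $\eta$ and $\eta'$ are distinct edges. Substituting $\eta'=\eta-\alpha-\beta$ gives
$$\alpha^2+\beta^2+\eta^2+\eta'^2=(\alpha+\beta)^2+(\eta-\beta)^2+(\eta-\alpha)^2=\ell_0^2+\ell_n^2+(\eta-\alpha)^2 .$$
Let $R$ be the set of all other edges. By (2.2),
$$\ell_1^2+\dots+\ell_{n-1}^2=(\eta-\alpha)^2+\sum_{\varepsilon\in R}\varepsilon^2 .$$
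Compare coefficients in the basis $\ell_1,\dots,\ell_n$. The nonzero integer forms being squared on the right must be $\ell_1,\dots,\ell_{n-1}$ up to sign, each occurring once.

Hence $\Lambda(G/R)$ is either $(1,\sigma_n)^\perp$ or $(1,\sigma_j,\sigma_n)^\perp$ for some $j$. So $G/R$ has either two vertices and at least five spanning trees, or three vertices and at least six. Neither is possible with four edges. ∎

If $\sigma=(1,\dots,1)$, Proposition 2.4 and (2.2) show that, apart from loops, $G$ is an $(n+1)$-cycle or a single vertex.

**Corollary 2.5.** *Let $(G,\sigma)$ be normalized with $\sigma_n\ge2$, and let $\ell_0=\alpha+\beta$ for distinct edges. Then $\ell_n$ is an oriented edge distinct from $\alpha$ and $\beta$.*

*Proof.* By Proposition 2.2, neither $\alpha$ nor $\beta$ is a loop. By Proposition 2.4 and symmetry, we need only treat the case $\ell_n=\pm\beta$. Then $\sigma^\beta=(0,\dots,0,1)$, so $G/\beta-\alpha$ has one spanning tree, and hence $n-1$ non-loop edges. By (2.3), some non-loop edge other than $\alpha,\beta$ becomes a loop in $G/\beta$. That edge is parallel to $\beta$. ∎

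## 3. The position of the two edges

Let $\alpha,\beta$ be distinct edges of a graph $G\subset S^2$. Remove small open discs $O_\alpha,O_\beta$ about their midpoints. Identify the remaining annulus with $(\mathbb R/2\mathbb Z)\times[0,1]$ so that $G$ meets its boundary at the integer points.

A cycle $C$ of $G$ containing both edges meets the annulus in two disjoint spanning arcs. Their lifts to the universal cover join $(i,0)$ to $(i+t,1)$, for all $i\in\mathbb Z$ and a single integer $t=t(C)$. We call $t(C)$ the *twisting* of $C$. A change of coordinates replaces the function $t$ by $\pm t+\text{constant}$.

Call $(\alpha,\beta)$ *narrow* if $|t(C)-t(C')|\le1$ for all cycles $C,C'$ containing both edges. This includes the case where no such cycle exists.

**Lemma 3.1.** *Each of the following conditions implies that $(\alpha,\beta)$ is narrow in $G$.*

*(a) An endpoint of one of the two edges lies on a face incident to the other.*

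*(b) A third edge $\alpha'$ is parallel to $\alpha$, and $(\alpha',\beta)$ is narrow in $G-\alpha$.*

*(c) There is a bond $\{\beta,\eta\}$ not containing $\alpha$, and $(\alpha,\eta)$ is narrow in $G/\beta$.*

*(d) The edges $\alpha,\alpha',\beta,\beta'$ form a 4-cycle in this order, and $(\alpha',\beta')$ is narrow in $G-\alpha$.*

*Proof.* Let $C$ be a cycle containing $\alpha$ and $\beta$.

(a) Say the endpoint is $b\in\beta$. Draw a spanning arc of the annulus from $\partial O_\alpha$ through the face to $b$, and then along $\beta$ to $\partial O_\beta$. The arc of $C$ that does not contain $b$ is disjoint from it. This leaves only two consecutive values for $t(C)$.

(b) The curve $\alpha\cup\alpha'$ bounds a disc not containing $\beta$. The path $C-\alpha$ meets this disc only in its endpoints. There is a homeomorphism of $S^2$ that takes $\alpha$ to $\alpha'$ and fixes all edges outside the disc. It takes every $C$ to a cycle of $G-\alpha$ through $\alpha'$ and $\beta$.

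(c) A circle meets $G$ only at the midpoints of $\beta$ and $\eta$. Let $O$ be the union of $O_\beta$, $O_\eta$ and the side of this circle not containing $\alpha$. The cycle $C$ contains $\eta$ and meets the disc $O$ in a single arc. An isotopy supported in $O\setminus(O_\beta\cup O_\eta)$ moves this arc to one that is independent of $C$.

So the twistings of $C$ for $(\alpha,\beta)$ and for $(\alpha,\eta)$ both agree, up to a sign and a constant independent of $C$, with its twisting in the annulus between $O_\alpha$ and $O$. Contracting $\beta$ does not change the twisting for $(\alpha,\eta)$.

(d) Let $C_0$ be the 4-cycle, and choose coordinates in which its arcs are vertical. Write $C=\alpha\cup\beta\cup P\cup P'$, where $P,P'$ are disjoint paths. Each path lies in one of the two closed discs bounded by $C_0$.

If $P,P'$ have the same endpoints as $\alpha',\beta'$, then $t(C)=0$. Otherwise they join opposite vertices of $C_0$, and so lie in different discs. In that case $t(C)=\pm1$, and the sign records which diagonal lies in which disc. The same description applies to the cycle $\alpha'\cup\beta'\cup P\cup P'$ of $G-\alpha$ and the pair $(\alpha',\beta')$. That pair is narrow, so only one sign occurs. ∎

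**Proposition 3.2.** *Let $(G,\sigma)$ be a plane changemaker graph. If $\sigma_i=1$ and $\ell_i=\alpha+\beta$ for distinct edges, then $(\alpha,\beta)$ is narrow.*

*Proof.* We induct on the number of coordinates. There is nothing to prove if either edge is a loop or a bridge. So we may contract the bridges, normalize, and take $i=0$. Then $\sigma_1\in\{1,2\}$.

*Case 1: $\sigma_1=1$.* The vector $u_1=e_0-e_1$ has norm two, so it is nonzero on exactly two edges, and these form a bond. By symmetry, assume $\beta(u_1)=1$ and $\alpha(u_1)=0$. Orient the other edge $\eta$ of the bond so that $\eta(u_1)=-1$. Then $\ell_0-\ell_1=\beta-\eta$, and so
$$\ell_1=\alpha+\eta .$$
By Lemma 3.1(c), it suffices to show that $(\alpha,\eta)$ is narrow in $G/\beta$. By Lemma 3.1(a), we may assume that these two edges have four distinct endpoints there. Say $\alpha$ runs from $c$ to $a$, and $\eta$ runs from $d$ to $b$.

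By Lemma 2.3, $G'=G/\beta-\alpha$ is a changemaker graph, and $\sigma^\beta_1=1$. By Proposition 2.2, the form
$$\ell_1(x)=x(a)+x(b)-x(c)-x(d)$$
is a sum of two edges of $G'$. There are two possibilities.

- One of them, $\alpha'$, runs from $c$ to $a$. Then $\ell_1=\alpha'+\eta$. The pair $(\alpha',\eta)$ is narrow in $G'$ by induction, and Lemma 3.1(b) applies.
- They run from $d$ to $a$ and from $c$ to $b$. They form a narrow pair in $G'$ by induction, and Lemma 3.1(d) applies.

*Case 2: $\sigma_1=2$.* Let $\alpha$ run from $c$ to $a$, and let $\beta$ run from $d$ to $b$. By Lemma 3.1(a), we may assume that these four vertices are distinct. Call them *terminals*.

By Lemma 2.1(c), $u_1$ is the indicator function of one side $S$ of a five-edge bond. Let $S'$ be the other side. Since $\ell_0(u_1)=2$, the bond consists of $\alpha,\beta$ and three further edges $\eta_1,\eta_2,\eta_3$, all oriented from $S'$ to $S$. Pairing with $u_1$ gives $2\ell_0-\ell_1=\alpha+\beta+\sum\eta_j$, that is,
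$$\ell_1=\ell_0-\eta_1-\eta_2-\eta_3 .$$

Let $x$ be the indicator function of $\{a,b\}\cup(S'\setminus\{c,d\})$. It is short, and $x_0=2$. If $\eta_j$ has $k_j$ terminal endpoints, then $\eta_j(x)=k_j-1$. So $x_1=5-\sum k_j$. Lemma 2.1(b) gives $x_1\le2$, and therefore
$$k_1+k_2+k_3\ge3.\tag{3.1}$$

The edges of a bond in a plane graph are cyclically ordered, and consecutive edges share a face. Assume that Lemma 3.1(a) does not apply. Then $\alpha$ and $\beta$ are not consecutive, so we may take the cyclic order to be $\alpha,\eta_1,\beta,\eta_2,\eta_3$. Moreover $\eta_1$ has no terminal endpoint, $\eta_2$ misses $a$ and $c$, and $\eta_3$ misses $b$ and $d$.

By (3.1) and symmetry, we may assume $k_3=2$ and $k_2\ge1$. Then $\eta_3$ is parallel to $\alpha$, and it shares a face with $\eta_2$, which contains an endpoint of $\beta$. So $(\eta_3,\beta)$ is narrow by Lemma 3.1(a), and $(\alpha,\beta)$ is narrow by Lemma 3.1(b). ∎

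## 4. Floer simple band sums

Floer homology has coefficients in $\mathbb Z/2$. A knot $K$ in a rational homology sphere $Y$ satisfies
$$\dim\widehat{HFK}(Y,K)\ge\dim\widehat{HF}(Y)\ge|H_1(Y)|.$$
We call $K$ *Floer simple* if the two outer terms are equal. In that case $Y$ is an L-space.

Fix distinct edges $\alpha,\beta$ of a connected plane graph $G$, and fix annulus coordinates as in §3. Write $I=[0,1]$.

### A model for the branched cover

Let $T=\mathbb R^2/(2\mathbb Z)^2$, and let $P=T/\{\pm1\}$ be the pillowcase. It consists of two unit squares glued along their common boundary $E$. The centres of the squares are the *poles*. They are the images of the points $q_\pm=(\frac12,\pm\frac12)\in T$. Identify $E$ with $\mathbb R/2\mathbb Z$, counterclockwise about $q_+$, so that the integer points are the midpoints of two opposite sides.

Let $B_\alpha,B_\beta\subset S^3$ be balls about the two crossings. Identify their exterior with $P\times I$ so that:

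- the annulus of §3 is $E\times I$;
- the link lies close to this annulus;
- the link meets $P\times\partial I$ in the corners.

One of the two *polar arcs* $\{\text{pole}\}\times I$ lies above the diagram, and the other lies below it.

Let $U$ be the union of $P\times\partial I$ and thin tubes about the polar arcs. Over $U$, the branched cover $Y_G\to S^3$ is isomorphic to $T\times I\to P\times I$. Indeed, both covers branch at the eight corners. Both are also trivial on the loop formed by the polar arcs and two arcs in $P\times\partial I$ crossing $E$ at $0$, since this loop misses the black surface. Fix such an isomorphism.

The balls $B_\alpha,B_\beta$ lift to solid tori $V_\alpha,V_\beta$, with boundaries $T\times\{0\},T\times\{1\}$ and cores $\kappa_\alpha,\kappa_\beta$. Give them product structures $S^1\times D^2$ that are linear on the boundary. The meridian of each is a diagonal direction of $T$.

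In the *straight model*, the link meets $P\times I$ in four vertical strands. This is the two-crossing alternating diagram of the Hopf link, and its double branched cover is
$$V_\alpha\cup(T\times I)\cup V_\beta=\mathbb{RP}^3 .$$
So the two meridians are different diagonals. Represent their directions by angles $\mu_\alpha,\mu_\beta\in\mathbb R$ with $\mu_\alpha=\mu_\beta+\pi/2$.

### The bands

Choose $q\in\{q_+,q_-\}$ and a smooth function $\theta:I\to\mathbb R$ with $\theta(0)\not\equiv\mu_\alpha$ and $\theta(1)\not\equiv\mu_\beta$ modulo $\pi$. For each $s\in I$, take a short segment in $T\times\{s\}$ through $q$ in direction $\theta(s)$. These segments sweep out a band. Extend its ends radially in $V_\alpha$ and $V_\beta$ to the cores. This defines a band sum of $\kappa_\alpha$ and $\kappa_\beta$.

Up to isotopy, the band sum depends only on $q$ and on the *index*
$$k=\Big\lfloor\frac{\theta(1)-\mu_\beta}{\pi}\Big\rfloor-\Big\lfloor\frac{\theta(0)-\mu_\alpha}{\pi}\Big\rfloor .$$
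Let $K_+$ be the band sum at $q_+$ of index $1$. Let $K_-$ be the band sum at $q_-$ of index $0$.

A band determines a relative orientation of $\kappa_\alpha$ and $\kappa_\beta$. This relative orientation does not depend on $q$, and it reverses when $k$ changes by one. Hence:

> **(4.1)** For any orientations of $\kappa_\alpha$ and $\kappa_\beta$, one of $K_+,K_-$ is an oriented band sum.

**Proposition 4.1.** *If $t(C)\in\{0,1\}$ for every cycle $C$ through $\alpha$ and $\beta$, then $K_+$ and $K_-$ are Floer simple in $Y_G$.*

*Proof.* Let $K=K_\pm$. We induct on the number of edges.

Suppose some edge $\varepsilon\ne\alpha,\beta$ is neither a loop nor a bridge. The graphs $G-\varepsilon$ and $G/\varepsilon$ are connected and satisfy the hypothesis. Their diagrams are the two resolutions of the crossing $\varepsilon$. So $Y_G$, $Y_{G-\varepsilon}$ and $Y_{G/\varepsilon}$ form a surgery triad along $\kappa_\varepsilon$, which is disjoint from $K$. Apply the surgery exact triangle for sutured Floer homology [GW, §4] to the exterior of $K$ with two meridional sutures. It gives
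$$\dim\widehat{HFK}(Y_G,K)\le|H_1(Y_{G-\varepsilon})|+|H_1(Y_{G/\varepsilon})|=|H_1(Y_G)|.$$
The last equality is deletion–contraction for spanning trees.

We may therefore assume that every edge other than $\alpha,\beta$ is a loop or a bridge.

*Case 1: $\alpha\cup\beta$ is not a cycle.* Then every crossing is nugatory, and $Y_G=S^3$. There is a sphere meeting the link only inside $B_\alpha$, which passes through that crossing. Its part outside $B_\alpha$ is a disc, and this disc lifts to a compressing disc for the exterior of $\kappa_\alpha$. So $\kappa_\alpha$ is unknotted, and likewise so is $\kappa_\beta$.

Take the circle that exhibits $\alpha$ as nugatory, and push it off $O_\alpha$ towards the side containing $\beta$. This gives an essential circle in the annulus that meets the diagram twice. It extends to a sphere in $P\times I$ that meets the link twice and each polar arc once. The lift of this sphere separates $\kappa_\alpha$ from $\kappa_\beta$ and meets the band in one arc. So $K$ is a connected sum of two unknots, and is Floer simple.

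*Case 2: $C=\alpha\cup\beta$ is a cycle.* Put $t=t(C)$. Remove all other crossings by Reidemeister I moves away from $U$ and the two balls. The link now meets $P\times I$ in four parallel strands that make $t$ half-turns around the annulus.

Let $\rho_\phi$ denote rotation of the sphere $P$ about its poles through angle $\phi$. We choose these rotations to be Euclidean near the poles, with $\rho_\pi$ the half-turn of both squares. The homeomorphism
$$(y,s)\mapsto(\rho_{-\pi ts}(y),s)$$
straightens the strands. Take the lift that is the identity on $T\times\{0\}$. Near $q_\pm\times\{s\}$ it is a rotation through $\mp\pi ts$. The signs are opposite because a rotation of an oriented sphere turns in opposite senses at its two poles. On $T\times\{1\}$ the lift is affine with linear part $(-1)^t$, so it extends radially over $V_\beta$.

Thus $K_+$ is carried to a band sum of index $1-t$ in the straight model, and $K_-$ is carried to one of index $t$. Both indices lie in $\{0,1\}$.

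The indices $1$ and $0$ are realized by the constant functions $\theta=\mu_\beta+\pi/4$ and $\theta=\mu_\beta+3\pi/4$. For either function, let $\gamma\subset T$ be the horizontal or vertical circle through $q$ in direction $\theta$. It meets each meridian once. So $\gamma\times I$ extends radially to an embedded annulus with boundary $\kappa_\alpha\cup\kappa_\beta$, and the band is a neighbourhood of a spanning arc of this annulus. The rest of the annulus is a disc bounded by $K$. Hence $K$ is an unknot in $\mathbb{RP}^3$, and is Floer simple. ∎

## 5. Proof of Theorem 1.1

### Quoted results

**(F1)** [GL] We have $H_1(X_G)=0$, and $H_2(X_G)$ is the first homology of the black surface, with intersection form $-\Lambda(G)$.

We use the following features of this construction. The arc at a crossing $\varepsilon$ is the cocore of a band of the black surface. As the surface is pushed in, this arc sweeps out a disc, whose preimage is a proper disc $\Delta_\varepsilon\subset X_G$ bounded by $\kappa_\varepsilon$. These discs are disjoint. Intersection with $\Delta_\varepsilon$ counts passages over the band, so we may orient $\Delta_\varepsilon$ to have $\Delta_\varepsilon\cdot x=-\varepsilon(x)$. If $\varepsilon$ is not a loop, cutting the band gives the black surface of $G/\varepsilon$. So removing a neighbourhood of $\Delta_\varepsilon$ from $X_G$ leaves $X_{G/\varepsilon}$.

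**(F2)** ([OS1, §3]; see also [G3, §4].) Restriction from $X_G$ identifies $\mathrm{Spin}^c(Y_G)$ with the characteristic covectors of $\Lambda$ modulo $2\Lambda$. The correction terms are
$$d(Y_G,\mathfrak s)=\max_{\chi\in\mathfrak s}\tfrac14\big(\operatorname{rank}\Lambda-|\chi|^2\big).$$

In (F3) and (F4), $K\subset Y$ is Floer simple, $|H_1(Y)|=p$, and an integer surgery on $K$ yields a homology sphere $Z$. Let $g$ be the Seifert genus of the dual knot in $Z$.

**(F3)** ([NW, §5]; it follows from Theorem 2.2 and Corollary 3.4 there.)
$$1+\frac{2g-1}{p}=\max_{\mathfrak s}\big(d(Y,\mathfrak s+PD[K])-d(Y,\mathfrak s)\big).$$

**(F4)** [R, Proposition 4.5] If $2g-1<p$, then $Z$ is an L-space. The hypothesis is stated there as the condition that the width $2g+p-1$ of $\widehat{HFK}$ be less than $2p$. The mapping cone proof is unchanged over a field.

**(F5)** [OS2] If $r$-surgery on a nontrivial knot in $S^3$ is an L-space, then $|r|\ge1$.

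### The candidate surgery

A *marked graph* consists of:

- a normalized plane changemaker graph $(G,\sigma)$;
- distinct edges $\alpha,\beta$, possibly loops, with $\ell_0=\alpha+\beta$;
- annulus coordinates in which every twisting lies in $\{0,1\}$;
- orientations of $\Delta_\alpha,\Delta_\beta$ as in (F1).

By (4.1), one knot $K\in\{K_+,K_-\}$ is an oriented band sum of $\partial\Delta_\alpha$ and $\partial\Delta_\beta$. It is Floer simple by Proposition 4.1.

The two discs and the band form a disc $\Delta\subset X_G$ bounded by $K$, and $\Delta\cdot x=-\ell_0(x)$. Attach a 2-handle along $K$, framed so that the sphere $\xi$ formed by $\Delta$ and the core of the handle has square $-1$. Call the resulting 4-manifold $X'$, and let $Z(G)=\partial X'$.

Sending $\xi$ to $e_0$ identifies $H_2(X')$ with
$$\sigma^\perp\oplus\mathbb Ze_0=\mathbb Z^{n+1},$$
carrying the negative of the standard form. So $Z(G)$ is an integer homology sphere. The second homology of the cobordism from $Y_G$ to $Z(G)$ is orthogonal to $\Lambda$, so this cobordism is negative definite. Turning it around and reversing its orientation gives
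$$Y_G=Z(G)_{+p}(J),\qquad p=|\sigma|^2,\tag{5.1}$$
where $J\subset Z(G)$ is the knot dual to $K$.

**Lemma 5.1.** *For every marked graph, $Z(G)$ is an L-space. If $\sigma=(1,\dots,1)$, then $Z(G)=S^3$ and $J$ is the unknot.*

*Proof.* Call $c\in\mathbb Z^{n+1}$ *odd* if all its coordinates are odd. For $j\equiv p\pmod2$, put
$$f(j)=\min\{|c|^2: c\text{ odd},\ c\cdot\sigma=j\}.$$
The characteristic covectors of $\Lambda$ are the restrictions of the odd vectors. The restriction of $c$ has norm $|c|^2-(c\cdot\sigma)^2/p$. By (F2), the correction terms of $Y_G$ are
$$d_j=\tfrac14\big(n-f(j)+j^2/p\big).$$
Here the $\mathrm{spin}^c$ structure depends only on $j$ modulo $2p$, and $d_{-j}=d_j$. Adding $PD[K]$ changes $c$ by $\pm2e_0$, and so changes $j$ by $\pm2$.

We claim that
$$0\le f(j+2)-f(j)\le8\qquad\text{for }0\le j\le p-2.\tag{5.2}$$
For each $k\ge0$, choose $A_k\subset\{0,\dots,k-1\}$ with $\sum_{i\in A_k}\sigma_i=\sigma_k-1$. Put $w_k=e_k-\sum_{i\in A_k}e_i$, so that $w_k\cdot\sigma=1$.

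Let $c$ attain $f(j+2)$, and let $k$ be the least index with $c_k>0$. Passing from $c$ to $c-2w_k$ increases the absolute value of no coordinate. So $f(j)\le f(j+2)$.

Now let $c$ attain $f(j)$, and let $k$ be the least index with $c_k<2\sigma_k$. Such an index exists because $j<2p$. Then $c_k+1\le2\sigma_k$, and $c_i-1\ge2\sigma_i$ for $i<k$. Hence
$$|c+2w_k|^2-|c|^2=4(c_k+1)-4\sum_{i\in A_k}(c_i-1)\le8\sigma_k-8(\sigma_k-1)=8 .$$
This proves (5.2).

It follows that, for $0\le j\le p-2$, the difference
$$d_{j+2}-d_j=\frac{j+1}{p}-\frac{f(j+2)-f(j)}4$$
has absolute value less than $2$. By symmetry and periodicity, $|d_{j+2}-d_j|<2$ for all $j$. Now (F3) gives $2g(J)-1<p$, and (F4) shows that $Z(G)$ is an L-space.

If $\sigma=(1,\dots,1)$, then $f(j)=p$ for $|j|\le p$. The maximum in (F3) is then $(p-1)/p$, so $g(J)=0$. Thus $Y_G$ is the connected sum of $Z(G)$ and $p$-surgery on the unknot. Apart from loops, $G$ is a cycle or a single vertex, so $Y_G$ is a lens space or $S^3$. Hence $Z(G)=S^3$. ∎

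**Proposition 5.2.** *For every marked graph, $Z(G)=S^3$.*

*Proof.* We induct on $n$. By Lemma 5.1, we may assume $\sigma_n\ge2$. By Corollary 2.5, $\ell_n$ is an oriented edge $\varepsilon$ distinct from $\alpha$ and $\beta$. Put $G_0=G/\varepsilon$ and $G_1=G$. Let $G_2$ be obtained by subdividing $\varepsilon$ into two edges $\varepsilon',\varepsilon''$.

The lattice of $G_0$ is $\ker\ell_n=(\sigma_0,\dots,\sigma_{n-1})^\perp$. For $x\in\Lambda(G_2)$, let $\bar x\in\Lambda(G)$ be its restriction to the old vertices. The map
$$x\mapsto\big(\bar x_0,\dots,\bar x_{n-1},\varepsilon'(x),\varepsilon''(x)\big)$$
is an isometry from $\Lambda(G_2)$ onto $(\sigma_0,\dots,\sigma_{n-1},\sigma_n,\sigma_n)^\perp$.

So $G_0$ and $G_2$ are normalized changemaker graphs, and $\ell_0=\alpha+\beta$ holds in both. Neither operation creates a new twisting value. Both graphs therefore inherit markings.

By (F1), we have inclusions $X_{G_0}\subset X_{G_1}\subset X_{G_2}$ that preserve a neighbourhood of $\Delta$. So the framed knot $K$ is the same in all three cases. The three diagrams differ only in a ball about $\varepsilon$, where the diagram of $G_m$ has a twist of $m$ crossings. Consequently $Z(G_0)$, $Z(G_1)$ and $Z(G_2)$ are Dehn fillings of one manifold, and the slope for $G_m$ has distance $m$ from the slope for $G_0$.

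By induction, $Z(G_0)=S^3$. Let $L\subset S^3$ be the core of its filling torus. Since $Z(G_1)$ and $Z(G_2)$ are homology spheres,
$$Z(G_1)=S^3_{\pm1}(L),\qquad Z(G_2)=S^3_{\pm1/2}(L).$$
By Lemma 5.1, $Z(G_2)$ is an L-space. By (F5), $L$ is the unknot. Therefore $Z(G)=Z(G_1)=S^3$. ∎

*Proof of Theorem 1.1.* The implication $3\Rightarrow1$ is immediate, and $1\Rightarrow2$ is Greene's theorem.

Assume statement 2. The diagram is reduced, so $G$ has no bridges, and we may take $\sigma$ normalized. If $\sigma=(1,\dots,1)$, then $G$ is a cycle and $Y_G$ is $p$-surgery on the unknot, with surgery dual $\kappa_\varepsilon$. Otherwise Propositions 2.2 and 3.2 provide a marking. Statement 3 then follows from (5.1) and Proposition 5.2.

The closed manifold $X'\cup B^4$ is the union of $X_G$ and the reversed trace of this surgery. We identified its homology with $\mathbb Z^{n+1}$ so that $H_2(X_G)=\sigma^\perp$. So the changemaker of the surgery is $\sigma$.

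Finally, in the inductive step, $\pm1$-surgery on the unknot $L$ changes the surgery coefficient of $J$ from $p-\sigma_n^2$ to $p$. It is therefore a right-handed full twist, and the linking number of $L$ with $J$ is $\pm\sigma_n$. This proves the last assertion. ∎

## 6. Applications

*Proof of Corollary 1.3.* Reduce the diagram, and apply the following test to each of its two checkerboard graphs $G$. If $G$ is a cycle or a single vertex, accept. Otherwise, for each pair of distinct oriented edges $\alpha,\beta$, proceed as follows.

1. Check that $Q=\sum_\varepsilon\varepsilon^2-(\alpha+\beta)^2$ is positive definite and unimodular. Give $\Lambda^*$ the form dual to $Q$.
2. Build an orthonormal set in $\Lambda^*$. At each stage, look for an edge whose projection to the orthogonal complement of the current set has norm one, and add that projection.
3. If this produces a basis $\ell_1,\dots,\ell_n$, choose signs so that $\alpha+\beta=-\sum\sigma_i\ell_i$ with all $\sigma_i\ge0$. Accept if $\sigma=(1,\sigma_1,\dots,\sigma_n)$ is a changemaker.

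Each step takes polynomial time. The changemaker condition is tested by sorting and checking the inequalities $\sigma_k\le1+\sum_{i<k}\sigma_i$. If the test accepts, then $\Lambda(G)\cong\sigma^\perp$.

Conversely, let $(G,\sigma)$ be a normalized changemaker graph with $\sigma_n\geq2$, and take $\alpha,\beta$ from Proposition 2.2. Then $Q=\sum_{i\ge1}\ell_i^2$, so the norm-one vectors of $\Lambda^*$ are $\pm\ell_1,\dots,\pm\ell_n$. Applying Proposition 2.4 to successive contractions gives, for each $k\ge1$, an edge of the form $\ell_k+\sum_{i>k}c_i\ell_i$. If $k$ is the largest index not yet found, this edge projects to $\ell_k$. So step 2 produces a basis, and the test accepts. The corollary now follows from Theorem 1.1. ∎

*Proof of Corollary 1.4.* Let $J$ be a nontrivial knot with a positive alternating surgery. Its *stable coefficients* $\rho_1\le\dots\le\rho_m$ are the entries of its changemaker that are at least $2$. They depend only on the Alexander polynomial of $J$ [M3, Chapter 2]. By definition,
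$$N=\sum_i\rho_i^2+\max_k\Big(\rho_k-\sum_{i<k}\rho_i\Big).$$
By [BKM, Theorem 1.2], either all alternating slopes of $J$ lie in $\{N-1,N\}$, or some knot with the same Alexander polynomial has $N-1$ as an alternating slope.

Take $\sigma=(1,1,2,3,5,5,8,11)$, which has norm $250$. Consider the following vectors of $\sigma^\perp$:
$$\begin{aligned}
v_1&=-e_0+e_1, & v_2&=e_0+e_1-e_2,\\
v_3&=-e_1-e_2+e_3, & v_4&=e_2+e_3-e_4,\\
v_5&=e_4-e_5, & v_6&=-e_3-e_4+e_6,\\
v_7&=-e_3-e_6+e_7, & v_8&=-e_1+e_2+e_4+e_5-e_7 .
\end{aligned}$$
They sum to zero, and the first seven form a basis. Their inner products show that $\sigma^\perp=\Lambda(G)$, where $v_i$ is the indicator function of vertex $i$ and the edges of $G$ are
$$37,\ 74,\ 45,\ 56,\ 63,\qquad 86,\ 87,\ 81,\ 13,\ 82,\ 82,\ 24 .$$
This graph is planar. The first five edges form a pentagon, and the others join an interior vertex $8$ to it. By Theorem 1.1, some knot $J$ has an alternating $250$-surgery with changemaker $\sigma$. Its stable coefficients are $(2,3,5,5,8,11)$, so $N=248+2=250$.

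Suppose a knot with these stable coefficients had an alternating $249$-surgery. Then $(1,2,3,5,5,8,11)^\perp=\ker\ell_0$ would be the lattice of a planar graph. Since $\ell_0(x)=x(2)-x(1)$, this is also the lattice of the graph obtained from $G$ by identifying vertices $1$ and $2$. That graph contains a subdivision of $K_{3,3}$, with parts $\{3,4,8\}$ and $\{1{=}2,\,6,\,7\}$.

Planarity of a graph is determined by its lattice ([G3, Theorem 3.8]; see [BKM, Remark 2.6]), so this is a contradiction. Hence $250$ is the only alternating slope of $J$. ∎
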